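\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bC}{\mathbb C}
\newcommand{\bV}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\gc}{\hat{\mathfrak g}_{crit}}
\newcommand{\ZC}{\mathfrak Z}
\newcommand{\zl}{\mathfrak z_\lambda}
\newcommand{\cG}{\check G}
\newcommand{\LG}{G(\!(t)\!)}
\newcommand{\GR}{\mathrm{Gr}_G}
\newcommand{\Opl}{\mathrm{Op}^{\lambda}}
\newcommand{\Opu}{\mathrm{Op}^{unr}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\mA}{\mathcal A}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
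\newcommand{\mH}{\mathcal H}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mR}{\mathcal R}
\newcommand{\mW}{\mathcal W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Lie}{Lie}

\title{Localization on the affine Grassmannian for all monodromy-free opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Fortuna showed that the twisted global section functor $\Gamma^\lambda$ on critically twisted $D$-modules on the affine Grassmannian is exact and faithful. We show that these functors induce equivalences between Hecke eigen-$D$-modules and all $\lambda$-regular modules at the critical level. The equivalence extends to every closed subscheme, possibly non-reduced, of the ind-scheme of monodromy-free opers. The case of regular opers is a theorem of Raskin and Yang. It follows that the category of modules with a fixed monodromy-free central character is independent of that character, as conjectured by Frenkel and Gaitsgory.
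\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{}
Fix a simple complex Lie algebra $\g$, with simply connected group $G$ and Langlands dual group $\cG$. We write $\gc$ for the affine Kac--Moody algebra at the critical level. All $\gc$-modules are discrete, and the central element acts on them by $1$. By \cite{FF}, the center $\ZC$ of the completed enveloping algebra is the algebra of functions on the ind-scheme of $\cG$-opers on the punctured disc.

The opers that are trivial as local systems form a non-reduced ind-subscheme $\Opu$. Its reduced part is the disjoint union, over the dominant weights $\lambda$, of the schemes $\Opl=\Spec\zl$ of $\lambda$-regular opers. The algebra $\zl$ is the image of $\ZC$ in the endomorphisms of the Weyl module $\bV^\lambda$ \cite{FG5}.

By a closed subscheme of $\Opu$ we mean one of the form $Y=\Spec B$, where $B$ is a discrete quotient of $\ZC$. We denote by $\mM_Y$ the category of all $\gc$-modules on which $\ZC$ acts through $B$.

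\subsection{}
Let $\mA$ be the category of critically twisted $D$-modules on $\GR=\LG/G[[t]]$, and let $\KL$ be the category of $G[[t]]$-integrable $\gc$-modules. For $\mF\in\mA$ and $M\in\KL$, the convolution $\mF\star M$ is a complex of $\gc$-modules.

For $M=\bV^0$ this complex computes the cohomology of $\mF$, and Frenkel and Gaitsgory \cite{FG1} proved that the global section functor is exact and faithful. Chen and Fortuna \cite{CF} proved the same for the twisted functors
\[
\Gamma^\lambda(\mF)=\Hom(\bV^\lambda,M_\mF)=H^0(\mF\star\bV^{\tau(\lambda)}),\qquad \tau(\lambda)=-w_0(\lambda).
\]
Here $M_\mF$ is the module over chiral differential operators attached to $\mF$ in \cite{AG}.

These functors are not full. For $\lambda=0$, Frenkel and Gaitsgory conjectured that one obtains an equivalence after replacing $\mA$ by a category of Hecke eigen-objects. They proved full faithfulness in \cite{FG2}. In \cite{FG4} they proved the equivalence on objects equivariant for the pro-unipotent radical $I_0$ of an Iwahori subgroup. The conjecture itself was proved by Raskin in rank one \cite{R2} and by Raskin and Yang in general \cite{RY}.

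For $\lambda\ne0$, the descriptions of $\mM_{\Opl}$ known to us all impose equivariance. The category $\KL$ is determined in \cite{FG6}, and an $I_0$-equivariant localization theorem is announced in \cite{CF}. Nam \cite{N} has recently given a spectral description of the Iwahori-equivariant derived category.

\subsection{}\label{def}
In this paper we describe the whole of $\mM_Y$, for every $Y$. Let $\mP$ be the $\cG$-torsor on $\Opu$ of horizontal trivializations of the universal oper. The functions on $\mP|_Y$ form a commutative algebra $\mR_Y$ in the category $\Rep\cG$ of all algebraic representations, and $\mR_Y^{\cG}=B$.

By geometric Satake, $\Rep\cG$ acts on $\mA$ from the right by exact functors $\mF\mapsto\mF\star V$. The \emph{Hecke category} is
\[
\mH_Y=\{\text{right $\mR_Y$-modules in }\mA\}=\mA\underset{\mathrm{pt}/\cG}{\times}Y .
\]
By \cite{FG3,FG6}, the structure sheaf of $Y$ corresponds to an object $\bV_Y\in\KL$, which is a left $\mR_Y$-module; see \S\ref{sph}. For $Y=\Opl$ this object is $\bV^\lambda$. We define a $B$-linear functor $\Phi_Y:\mH_Y\to\mM_Y$ by
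\[
\Phi_Y(X)=\operatorname{coeq}\big(H^0(X\star\mR_Y\star\bV_Y)\rightrightarrows H^0(X\star\bV_Y)\big).
\]
It commutes with the action of $\LG$. For $Y=\Opl$ it sends the \emph{free object} $\mF\star\mR_Y$ to $\Gamma^{\tau(\lambda)}(\mF)$.

\subsection{Statement of the Main Theorem}

\begin{thm}\label{main}\leavevmode
\begin{enumerate}
\item For all $\mF\in\mA$ and $M\in\KL$, the complex $\mF\star M$ is concentrated in degree $0$. It is nonzero if $\mF$ and $M$ are nonzero.
\item For every closed subscheme $Y\subset\Opu$, the functor $\Phi_Y:\mH_Y\to\mM_Y$ is an equivalence of abelian categories.
\end{enumerate}
\end{thm}

Part (1) for Weyl modules is the theorem of \cite{CF}, which we use. Part (2) for $Y=\mathrm{Op}^0$ is the theorem of \cite{RY} at the level of abelian categories, and our argument does not rely on it. Raskin and Yang also treat a renormalized DG enhancement, which we do not discuss. Taking $I_0$-equivariant objects for $Y=\Opl$ gives the equivalence announced in \cite{CF}; see Remark \ref{adjoint}.

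When $Y$ is a point $\chi$, the category $\mH_\chi$ depends only on the torsor $\mP_\chi$. This gives the following translation principle.

\begin{cor}
Let $\chi$ and $\chi'$ be monodromy-free opers on the punctured disc. Every isomorphism of their underlying local systems induces an equivalence $\mM_\chi\simeq\mM_{\chi'}$ commuting with the action of $\LG$.
\end{cor}

Frenkel and Gaitsgory conjectured this for arbitrary opers; see the introductions of \cite{FG3,FG6}. The corollary settles their conjecture for the trivial local system. The theorem of \cite{RY} gives the case where $\chi$ and $\chi'$ both lie in $\mathrm{Op}^0$.

The proof of Theorem \ref{main} rests on two statements.
\begin{itemize}
\item A class of objects that contains the $I_0$-equivariant ones and is stable under subobjects, extensions, filtered colimits and the loop group contains every object (Proposition \ref{dev}).
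\item For $Y=\Opl$, the theorem holds on $I_0$-equivariant objects (Proposition \ref{iwa}).
\end{itemize}
The first is an abelian form of the method of \cite{RY}, which combines Moy--Prasad theory \cite{MP,Y} with Beilinson--Bernstein localization for the Levi factors of parahorics. The second is proved by moving objects into a Whittaker category with wall-crossing functors. The idea of testing localization on Whittaker objects is taken from \cite{R2}, and related uses of Whittaker models appear in \cite{ABBGM,FG2,N}.

\subsection{}
Section \ref{s1} collects the results we need on the center and on $\KL$, and introduces the derived functors and the right adjoint of $\Phi_Y$. Section \ref{s2} states the two propositions, and Section \ref{s3} deduces the Main Theorem from them. They are proved in Sections \ref{s4} and \ref{s5}.

\subsection{Conventions}
Categories are abelian, with two exceptions. We write $\mathbf D$ for the DG category of critically twisted $D$-modules on $\GR$, and $\mathbf C$ for the compactly generated DG category of $\gc$-modules, as in \cite[\S3]{RY}. Both carry strong actions of $\LG$ at the critical level, and $t$-structures compatible with filtered colimits. The bounded below part of $\mathbf C$ is the bounded below derived category of $\gc$-modules.

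Convolution takes values in $\mathbf C$. It is $\LG$-equivariant and commutes with colimits in each variable. The center acts on the cohomology of $\mF\star M$ through its action on $M$.

We fix a maximal torus $T\subset G$ with Lie algebra $\mathfrak h$ and Weyl group $W$, and opposite maximal unipotent subgroups $N$ and $N^-$. As usual, $\rho$ and $\check\rho$ are the half-sums of the positive roots and coroots.

\section{The center, spherical modules and the functor $\Phi_Y$}\label{s1}

\subsection{The center}\label{center}
Let $p_j$ be homogeneous generators, of degrees $d_j$, of the invariant polynomials on $\g$. The algebra $\ZC$ is topologically generated by the Segal--Sugawara operators $S_{j,m}$, $m\in\mathbb Z$ \cite{FF,F}. The operator $S_{j,m}$ is a convergent sum of monomials
\[
(a_1t^{n_1})\cdots(a_lt^{n_l}),\qquad l\le d_j,\quad n_1+\dots+n_l=m,
\]
where the $a_i\in\g$ are weight vectors whose weights add up to $0$. Identify $\g(\!(t)\!)$ with its dual by $\operatorname{Res}(\cdot,\cdot)\,dt/t$. Then the symbol of $S_{j,m}$ is the function that sends $\phi\in\g(\!(t)\!)$ to the coefficient of $t^{-m}$ in $p_j(\phi)$. The loop group of the adjoint group $G_{ad}$ acts trivially on $\ZC$ \cite[\S3.7]{BD}.

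Let $I_\lambda$ be the kernel of $\ZC\to\zl$. We use the following facts from \cite[\S2.9]{FG2} and \cite{FG5}. The algebra $\zl$ is a polynomial algebra in countably many variables. The ideal $I_\lambda$ is topologically generated by the $S_{j,m}$ with $m>0$ and finitely many further elements. Hence
\begin{equation}\label{fg}
\text{the image of $I_\lambda$ in any discrete quotient of $\ZC$ is finitely generated.}
\end{equation}
The torsor $\mP|_{\Opl}$ has a Borel reduction and lives on an affine space, so it is trivial.

\subsection{Spherical modules}\label{sph}
Let $\Psi$ be the Drinfeld--Sokolov functor.

\begin{thm}[Frenkel--Gaitsgory]\label{FGsph}\leavevmode
\begin{enumerate}
\item The functor $\Psi$ is a $\ZC$-linear equivalence from $\KL$ to the category of discrete $\ZC$-modules supported on $\Opu$, and $\Psi(\bV^\lambda)\simeq\zl$.
\item For $V\in\Rep\cG$ and $M\in\KL$ there are natural isomorphisms $V\star M\simeq V_\mP\otimes_\ZC M$, compatible with tensor products of representations. Here $V_\mP$ is the bundle associated with $\mP$.
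\end{enumerate}
\end{thm}

Part (1) is proved in \cite{FG5,FG6}. Part (2) is \cite[Theorem 1.10]{FG3}, where $G$ is adjoint. For an arbitrary reductive group it is contained in the compatibility of the equivalence (1) with geometric Satake \cite{GLC}.

For $Y=\Spec B$ we define $\bV_Y$ by $\Psi(\bV_Y)=B$. Then $\mN\mapsto\bV_Y\otimes_B\mN$ is an equivalence from $B$-modules to $\KL\cap\mM_Y$. The isomorphisms in (2) amount to a left $\mR_Y$-module structure on each object of $\KL\cap\mM_Y$, extending the action of $B$. This is the structure used in \S\ref{def}.

\subsection{Twisted global sections}

\begin{thm}[\cite{FG1,CF}]\label{CF}
For every dominant $\lambda$ and every $\mF\in\mA$, the complex $\mF\star\bV^\lambda$ is concentrated in degree $0$. The functor $\mF\mapsto\mF\star\bV^0$ is faithful.
\end{thm}

We explain how to obtain this form from the references. The complex $\mF\star\bV^\lambda$ computes the cohomology of $\mF$ tensored with the homogeneous vector bundle whose fiber is the irreducible $\g$-module of highest weight $\lambda$. Its higher cohomology is effaceable, because a coherent $\mF$ embeds in a sum of direct images from translates of the big cell. So the higher cohomology vanishes as soon as the functors $\Gamma^\mu$ are exact.

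That exactness is the main theorem of \cite{CF}, where $G$ is adjoint. For simply connected $G$, both halves of the argument of \cite{CF} are available in \cite{FG6}. The submodule of $M_\mF$ killed by $I_\mu$ is an exact functor of $\mF$ by \cite[Proposition 2.12]{FG6}, and $\bV^\mu$ is projective in $\KL\cap\mM_{\mathrm{Op}^\mu}$ by Theorem \ref{FGsph}(1).

\subsection{Derived functors}\label{derived}
Suppose that $\mF\star\bV_Y$ is concentrated in degree $0$ for all $\mF\in\mA$. For now this is known for $Y=\Opl$, and in \S\ref{part1} it will be proved for all $Y$. For $X\in\mH_Y$, let $L_i\Phi_Y(X)$ be the $i$-th homology of the bar complex
\[
\cdots\to X\star\mR_Y\star\mR_Y\star\bV_Y\to X\star\mR_Y\star\bV_Y\to X\star\bV_Y .
\]
The terms are exact in $X$. So the $L_i\Phi_Y$ form a homological $\delta$-functor commuting with filtered colimits, and $L_0\Phi_Y=\Phi_Y$.

For a free object $X=\mF\star\mR_Y$, the bar complex is a resolution of $\mF\star\bV_Y$. Since $\mR_Y$ is flat over $B$, a free resolution of a $B$-module $\mN$ gives
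\begin{equation}\label{tor}
L_i\Phi_Y\big(\mF\star(\mR_Y\otimes_B\mN)\big)\simeq\Tor_i^B(\mF\star\bV_Y,\mN).
\end{equation}

\subsection{The right adjoint}\label{adj}
From now on $\lambda$ is fixed, and we omit the subscript $Y$ when $Y=\Opl$. The functor $\Phi:\mH\to\mM$ preserves colimits and both categories are Grothendieck, so $\Phi$ has a right adjoint $R$. We denote the unit by $\eta$, the counit by $\epsilon$, and the first right derived functor of $R$ by $R^1$.

The functor $-\star\bV^\lambda:\mathbf D\to\mathbf C$ preserves compact objects, since $\GR$ is ind-proper; see \cite[Proposition 22.10.1]{FG2} and \cite[\S3.3]{RY}. Its right adjoint $\mathbf R$ therefore preserves colimits, and so is again equivariant \cite[Appendix D]{Ga}. By Theorem \ref{CF}, $\mathbf R$ is left $t$-exact.

Adjunction identifies the $D$-module underlying $RM$ with $H^0\mathbf R(M)$. Embedding $M$ in an injective object of $\mM$ and taking the long exact sequence for $\mathbf R$, we get
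\begin{equation}\label{R}
RM=H^0\mathbf R(M),\qquad R^1M\subset H^1\mathbf R(M)
\end{equation}
as $D$-modules. In particular, $R$ commutes with filtered colimits.

\section{Classes of objects stable under the loop group}\label{s2}

In this section $\mE$ is one of the categories $\mH$ and $\mM$.

\subsection{}\label{action}
We recall what the action of $\LG$ on $\mE$ provides; see \cite[\S\S20, 22]{FG2}. Let $C$ be a commutative algebra, $X$ an object of $\mE$ with an action of $C$, and $g\in G(C(\!(t)\!))$. Then there is a \emph{twist} ${}^gX$, which again has an action of $C$. For a $\gc$-module it is the same $C$-module, with $a\in\gc$ acting by $\Ad_{g^{-1}}a$. For a $D$-module it is the translate by $g$.

Let $K$ be a parahoric subgroup or a Moy--Prasad subgroup (see \S\ref{MP}). The central extension splits over each parahoric, and canonically so over its pro-unipotent radical. A weakly $K$-equivariant object $X$ carries a $K$-equivariant homomorphism of Lie algebras
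\[
\beta:\Lie K\to\End_\mE(X).
\]
For a $\gc$-module, $\beta(a)$ is the derivative of the action of $K$ minus the action of $a\in\gc$. The object is \emph{$K$-equivariant} if $\beta=0$, and \emph{$(K,\psi)$-equivariant} if $\beta=-\psi$ for a character $\psi$.

For pro-unipotent $K$, the equivariant objects form a full subcategory $\mE^K$ that is closed under subquotients, extensions and direct sums. Every object is the union of its subobjects equivariant for congruence subgroups.

There is an exact faithful functor $\omega$ from $\mE$ to $\gc$-modules that commutes with colimits, with twists and with $\beta$. For $\mM$ it is the inclusion, and for $\mH$ it is $X\mapsto X\star\bV^0$. In both cases $S_{j,m}$ kills $\omega(X)$ for $m>0$.

The functors $L_i\Phi$ commute with twists. So do $R$, $R^1$, $\eta$ and $\epsilon$. Indeed, twisting is an autoequivalence of the categories of $C$-linear objects that commutes with $\Phi$. It therefore commutes with the right adjoint of $\Phi$ on those categories, and with its derived functors. These are computed on underlying objects, because forgetting the action of $C$ has an exact left adjoint.

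\subsection{}

\begin{defn}
A class $\mK$ of objects of $\mE$ is \emph{stable} if it is closed under subobjects, extensions and filtered colimits, and if $X\in\mK$ implies ${}^gX\in\mK$ for all $C$, $X$ and $g$ as above.
\end{defn}

For example, consider a left exact functor from $\mE$ to $\mH$ or $\mM$ that commutes with filtered colimits and twists. The objects that it kills form a stable class.

\begin{prop}\label{dev}
A stable class that contains $\mE^{I_0}$ contains every object of $\mE$.
\end{prop}

\begin{prop}\label{iwa}
For $X\in\mH^{I_0}$ and $M\in\mM^{I_0}$, we have $L_i\Phi(X)=0$ for $i>0$, and the maps $\eta_X$ and $\epsilon_M$ are isomorphisms.
\end{prop}

By \eqref{R}, the functors $R$ and $R^1$ preserve $I_0$-equivariance. So Proposition \ref{iwa} says that $\Phi$ and $R$ are inverse equivalences between $\mH^{I_0}$ and $\mM^{I_0}$. In particular, $R$ is exact on $\mM^{I_0}$.

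\section{Proof of the Main Theorem}\label{s3}

We assume Propositions \ref{dev} and \ref{iwa}. We first prove part (2) for $Y=\Opl$, then part (1), and finally part (2) in general.

\subsection{Exactness}

\begin{lemma}\label{exact}
We have $L_i\Phi=0$ on $\mH$ for $i>0$. In particular, $\Phi$ is exact.
\end{lemma}

\begin{proof}
Trivialize $\mP$ over $\Opl$, so that $\mR=\mO(\cG)\otimes\zl$. Let $B_0\subset\zl$ be generated by finitely many of the polynomial variables, and put $\mR_0=\mO(\cG)\otimes B_0$. Every $X\in\mH$ is the filtered colimit, over $B_0$, of the objects $X\star_{\mR_0}\mR$. So it suffices to show, for fixed $B_0$, that the functors
\[
T_i(X)=L_i\Phi(X\star_{\mR_0}\mR)
\]
vanish for $i>0$. They form a $\delta$-functor, because $\zl$ is free over $B_0$. They commute with filtered colimits and twists, and for $i>0$ they vanish on $\mH^{I_0}$.

Let $d$ be the dimension of the smooth variety $\Spec\mR_0$. Since $\cG$ is reductive, the diagonal $\mR_0$-bimodule has an equivariant resolution of length $d$ by direct summands of bimodules $\mR_0\otimes V\otimes\mR_0$. This resolution splits as a complex of equivariant left modules. Hence $X\star_{\mR_0}\mR$ has a resolution of length $d$ by direct summands of free objects, and $T_i=0$ for $i>d$.

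Now let $i>0$ and suppose that $T_{i+1}=0$. Then $T_i$ is left exact, so it vanishes by Proposition \ref{dev}. Descending induction on $i$ finishes the proof.
\end{proof}

\subsection{The unit and the counit}

\begin{lemma}\label{unit}
The unit $\eta_X$ is an isomorphism for all $X\in\mH$. The counit $\epsilon_M$ is injective for all $M\in\mM$.
\end{lemma}

\begin{proof}
The functors $R\Phi$ and $\Phi R$ are left exact, hence so are $\ker\eta$ and $\ker\epsilon$. Both kernels commute with filtered colimits and twists, and vanish on $I_0$-equivariant objects. By Proposition \ref{dev} they are zero.

Thus $\eta$ is an injective map from an exact functor to a left exact functor. By the snake lemma $\operatorname{coker}\eta$ is left exact, and it vanishes for the same reason.
\end{proof}

\subsection{Extensions}
Write $\Gamma\mG=\mG\star\bV^\lambda$ for $\mG\in\mA$. The functor $\Gamma$ is exact, and $R$, viewed as a functor to $\mA$, is its right adjoint. So there is a natural exact sequence
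\begin{equation}\label{five}
\Ext^1_\mM(\Gamma\mG,M)\xrightarrow{\ c\ }\Hom_\mA(\mG,R^1M)\longrightarrow\Ext^2_\mA(\mG,RM).
\end{equation}
The map $c$ sends an extension to its connecting map $R\Gamma\mG\to R^1M$, composed with $\mG\to R\Gamma\mG$.

\begin{lemma}\label{R1I}
If $M\in\mM^{I_0}$, then $R^1M=0$.
\end{lemma}

\begin{proof}
The $D$-modules $RM$ and $R^1M$ are $I_0$-equivariant, so they are unions of subobjects of finite length. Let $\mG\subset R^1M$ have finite length, and let
\[
o\in\Ext^2_\mA(\mG,RM)\subset\Hom_{\mathbf D}(\mG,RM[2])
\]
be the image of this inclusion in \eqref{five}. Since $\mG$ is compact, $o$ factors through $\mG_1[2]$ for a subobject $\mG_1\subset RM$ of finite length.

Choose a Schubert variety supporting $\mG$ and $\mG_1$. Its $I_0$-orbits are affine spaces. By \cite[\S3.3]{BGS}, the $I_0$-equivariant $D$-modules of finite length on it have enough projectives, and their Ext groups agree with those computed in $\mathbf D$. So $o$ is killed by a surjection $\mG'\to\mG$ with $\mG'$ equivariant.

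By \eqref{five}, the composite $\mG'\to R^1M$ is $c(E)$ for an extension $E$ of $\Gamma\mG'$ by $M$. This extension lies in $\mM^{I_0}$, where $R$ is exact. Hence $c(E)=0$, and so $\mG=0$.
\end{proof}

\begin{lemma}\label{R1colim}
The class of $M\in\mM$ with $R^1M=0$ is closed under filtered colimits.
\end{lemma}

\begin{proof}
First, $R^1M=0$ as soon as $c=0$ for all coherent $\mG$. To see this, embed $M$ in an injective object $M'$. Then $R^1M$ is a quotient of $R(M'/M)$. For a coherent $\mG\subset R(M'/M)$, the map $\mG\to R^1M$ is the value of $c$ on the pullback of $M'$ along $\Gamma\mG\to M'/M$.

Now let $M=\varinjlim M_a$ with $R^1M_a=0$, and let $\mG$ be coherent. By naturality of $c$, it suffices to show that every class in $\Ext^1_\mM(\Gamma\mG,M)$ comes from some $\Ext^1_\mM(\Gamma\mG,M_a)$.

The object $\Gamma\mG$ is compact in $\mathbf C$. So it is a finitely generated module, and the class comes from an extension $E_a$ of $\Gamma\mG$ by $M_a$ in the category of all $\gc$-modules. Let $e_1,\dots,e_n\in E_a$ lift generators of $\Gamma\mG$. The submodule $I_\lambda E_a\subset M_a$ is generated by the spaces $I_\lambda e_i$, so it is finitely generated by \eqref{fg}. It maps to zero in $M$, hence in some $M_b$. The pushout of $E_a$ along $M_a\to M_b$ then lies in $\mM$.
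\end{proof}

\begin{lemma}\label{R1}
We have $R^1\Phi(X)=0$ for all $X\in\mH$, where $R^1\Phi$ denotes the composite $R^1\circ\Phi$.
\end{lemma}

\begin{proof}
The functors $\Phi$ and $R\Phi\simeq\mathrm{id}$ are exact, so $R^1\Phi$ is left exact. It commutes with twists. By Lemma \ref{R1colim} the objects that it kills form a stable class, and by Lemma \ref{R1I} this class contains $\mH^{I_0}$. Now apply Proposition \ref{dev}.
\end{proof}

\subsection{Part (2) for $\lambda$-regular opers}
Let $\mK$ be the class of $M\in\mM$ for which $\epsilon_M$ is an isomorphism. It contains $\mM^{I_0}$ and is closed under filtered colimits and twists. Consider an exact sequence $0\to M'\to M\to M''\to0$ in $\mM$.

Suppose that $M\in\mK$. Since $\epsilon_{M''}$ is injective,
\[
\Phi RM'=\ker(\Phi RM\to\Phi RM'')=\ker(M\to M'')=M' ,
\]
so $M'\in\mK$. Suppose instead that $M',M''\in\mK$. Then $R^1M'=0$ by Lemma \ref{R1}, so $\Phi R$ preserves the exactness of the sequence. The five lemma gives $M\in\mK$.

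Thus $\mK$ is stable, and $\epsilon$ is an isomorphism by Proposition \ref{dev}. Together with Lemma \ref{unit}, this shows that $\Phi$ is an equivalence.

\subsection{Part (1)}\label{part1}
By \eqref{tor} and Lemma \ref{exact}, the module $\mF\star\bV^\lambda$ is flat over $\zl$. A finitely presented $\zl$-module $\mN$ is induced from a polynomial ring in finitely many variables, so it has a finite projective resolution. Hence
\[
\mF\star(\bV^\lambda\otimes_{\zl}\mN)\simeq(\mF\star\bV^\lambda)\otimes_{\zl}\mN\simeq\Phi\big(\mF\star(\mR\otimes_{\zl}\mN)\big),
\]
and this is concentrated in degree $0$. Filtered colimits extend this to all $\mN$. The $D$-module $\mF\star(\mR\otimes_{\zl}\mN)$ has $\mF\otimes_\bC\mN$ as a direct summand. Since $\Phi$ is faithful, the convolution is nonzero when $\mF$ and $\mN$ are nonzero.

By Theorem \ref{FGsph}(1) and \eqref{fg}, every $M\in\KL$ is a directed union of finite iterated extensions of modules $\bV^\lambda\otimes_{\zl}\mN$, for varying $\lambda$. Part (1) follows.

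\subsection{Part (2) in general}
By part (1), the construction of \S\ref{derived} applies to every $Y=\Spec B$. Moreover $(\mF\star\bV_Y)\otimes_B\mN=\mF\star(\bV_Y\otimes_B\mN)$ is exact in $\mN$, so $\mF\star\bV_Y$ is flat over $B$.

Let $Y'\subset Y$ be closed. The map of bar complexes gives a map of $\delta$-functors $L_i\Phi_Y|_{\mH_{Y'}}\to L_i\Phi_{Y'}$. By \eqref{tor} and flatness, both send a free object $\mF\star\mR_{Y'}$ to $\mF\star\bV_{Y'}$ for $i=0$ and to zero for $i>0$. Every object is a quotient of a free one, so
\begin{equation}\label{res}
L_i\Phi_Y|_{\mH_{Y'}}\simeq L_i\Phi_{Y'}.
\end{equation}
The subcategories $\mH_{Y'}\subset\mH_Y$ and $\mM_{Y'}\subset\mM_Y$ consist of the objects killed by the ideal of $Y'$. So the theorem for $Y$ implies the theorem for $Y'$.

After splitting $Y$ according to $\lambda$ and enlarging it, we may therefore assume that $Y_{red}=\Opl$. The kernel of $B\to\zl$ is nilpotent by \eqref{fg}. So every object of $\mH_Y$ is a finite iterated extension of objects of $\mH$, and $\Phi_Y$ is exact by \eqref{res} and Lemma \ref{exact}.

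The remaining argument is of a kind familiar from deformations of abelian categories \cite{LV}. By induction we may assume that $\Phi_{Y'}$ is an equivalence, where $Y'=\Spec B/J$ and $J^2=0$. Let $Q=\mF\star\mR_Y$ be a free object and let $X'\in\mH_{Y'}$. Since $Q$ is flat over $B$, pullback gives bijections
\[
\Ext^i_{\mH_{Y'}}(Q/JQ,X')\xrightarrow{\ \sim\ }\Ext^i_{\mH_Y}(Q,X'),\qquad i=0,1.
\]
For $i=1$ the inverse is $E\mapsto E/JE$. The same holds in $\mM_Y$ for the flat object $\Phi_YQ$. Therefore
\begin{equation}\label{ext}
\Ext^i_{\mH_Y}(Q,X')\xrightarrow{\ \sim\ }\Ext^i_{\mM_Y}(\Phi_YQ,\Phi_YX'),\qquad i=0,1.
\end{equation}

Let $X\in\mH_Y$. The five lemma, applied with $0\to JX\to X\to X/JX\to0$, shows that $\Phi_Y$ is bijective on $\Hom(Q,X)$. Every object has a presentation by free objects, so $\Phi_Y$ is fully faithful.

Finally, let $M\in\mM_Y$. Both $JM$ and $M/JM$ lie in the image of $\Phi_{Y'}$. Choose a surjection $\Phi_YQ\to M/JM$ with $Q$ free, and pull $M$ back along it. The result is an extension of $\Phi_YQ$ by $JM$ that surjects onto $M$, and it lies in the image of $\Phi_Y$ by \eqref{ext}. Applying this also to the kernel of the surjection, we write $M$ as the cokernel of a map between objects of the image. Since $\Phi_Y$ is exact and fully faithful, $M$ lies in the image. This proves Theorem \ref{main}. \qed

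\begin{remark}\label{adjoint}
In \cite{FG4,CF} the Hecke category is defined on the Grassmannian of $G_{ad}$, using a lift of $\mP$ to the simply connected cover of $\cG$. The algebra of functions on this lift is strongly graded by the group of components of $\mathrm{Gr}_{G_{ad}}$, and its part of degree zero is $\mR$. So restriction to the neutral component identifies that Hecke category with ours.
\end{remark}

\section{Proof of Proposition \ref{dev}}\label{s4}

Let $\mK$ be a stable class containing $\mE^{I_0}$. Call an object \emph{bad} if it is not in $\mK$, and suppose that bad objects exist.

\subsection{A bad object of minimal depth}\label{MP}
Let $x\in X_*(T)\otimes\mathbb R$. For $\alpha$ a root or zero, give $\g_\alpha t^n$ the \emph{$x$-degree} $\langle\alpha,x\rangle+n$. For $r\ge0$, the Moy--Prasad subgroups $K_{x,r}\supset K_{x,r+}$ have as Lie algebras the parts of $x$-degree $\ge r$ and $>r$. The group $K_{x,0}$ is a parahoric. We denote by $L_x$ its Levi subgroup, whose Lie algebra is the part of $x$-degree $0$.

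Since $\mK$ is closed under directed unions, some bad object is equivariant for a congruence subgroup. Let $r$ be the infimum of the $r'\ge0$ for which some bad object is equivariant for some $K_{x',r'+}$.

This infimum is attained. Choose such pairs $(x_n,r_n)$ with $r_n\to r$. Twisting by cocharacters of $T$ translates the $x_n$, so after passing to a subsequence we may assume that $x_n\to x$. Then $K_{x,r+}\subset K_{x_n,r_n+}$ for large $n$, because this inclusion amounts to finitely many strict inequalities. So there is a bad $K_{x,r+}$-equivariant object.

Put $K=K_{x,r+}$, $K'=K_{x,r}$ and $H=K'/K$. Then $H$ is a vector group if $r>0$, and $H\simeq L_x$ if $r=0$. In both cases the center $Z$ of $U(\Lie H)$ is Noetherian. By an \emph{$H$-object} we mean a weakly $K'$-equivariant object for which $\beta$ vanishes on $\Lie K$. Through $\beta$, the algebra $Z$ acts on every $H$-object by endomorphisms of $H$-objects.

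\begin{lemma}\label{field}
There are an algebraically closed field $k\supset\bC$, a homomorphism $\xi:Z\to k$, and a bad $k$-linear $H$-object on which $Z$ acts through $\xi$.
\end{lemma}

\begin{proof}
Let $X_0$ be bad and $K$-equivariant. Its weak average from $K$ to $K'$ is an $H$-object. A scheme-theoretic section $g:H\to K'$ identifies this average with ${}^g(\mO(H)\otimes X_0)$. If the average were in $\mK$, then so would be $\mO(H)\otimes X_0$ and its subobject $X_0$. So bad $H$-objects exist.

Let $\mathfrak a\subset Z$ be maximal among the ideals that kill some bad $H$-object, and let $X_1$ be such an object. The ideal $\mathfrak a$ is prime. Indeed, if $ff'\in\mathfrak a$ with $f,f'\notin\mathfrak a$, then $fX_1$ and $X_1/fX_1$ lie in $\mK$ by maximality, and hence so does $X_1$.

Let $k$ be an algebraic closure of the fraction field of $Z/\mathfrak a$. The kernel of $X_1\to X_1\otimes_Zk$ is the directed union of the kernels of the elements $f\notin\mathfrak a$, so it lies in $\mK$. The image is therefore bad, and so is $X_1\otimes_Zk$.
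\end{proof}

Let $X$ be the object given by the lemma. We derive a contradiction separately for $r>0$ and $r=0$.

\subsection{The case $r>0$}
Here $\xi$ is a $k$-valued linear form on the part of $x$-degree $r$. Let $\phi\in\g\otimes k[t,t^{-1}]$ be the element of $x$-degree $-r$ that represents $-\xi$. The following computation is of the same kind as those in \cite{CK}.

\begin{lemma}
The element $\phi$ is nilpotent.
\end{lemma}

\begin{proof}
The module $\omega(X)$ is nonzero, so it has a nonzero vector $v$ fixed by the pro-unipotent group $K'$. Elements of $x$-degree $>r$ kill $v$, and an element $a$ of $x$-degree $r$ acts on $v$ by $-\xi(a)$.

Put $m=rd_j>0$. Since $p_j$ is $T$-invariant, $p_j(\phi)=0$ unless $m$ is an integer, and in that case $p_j(\phi)=ct^{-m}$ with $c\in k$. Assume that $m$ is an integer. Every monomial of $S_{j,m}$ has total $x$-degree $rd_j$.

A monomial of this total degree and of length less than $d_j$ has a factor of degree $>r$. Moving that factor to the right and using induction on the length, we see that the monomial kills $v$. The same argument applies to a monomial of length $d_j$, unless all its factors have degree $r$. So $S_{j,m}$ acts on $v$ by the value of its symbol at $\phi$, which is $c$. But $S_{j,m}$ kills $\omega(X)$. Hence $p_j(\phi)=0$ for all $j$.
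\end{proof}

Setting $t=1$ turns the $x$-degree into an $\mathbb R/\mathbb Z$-grading of $\g$, whose part of degree zero is $\Lie L_x$. By the graded Jacobson--Morozov theorem, there is a cocharacter $\check\mu$ of $L_x$ over $k$ for which $\phi$ has weight $2$. (If $\phi=0$, take $\check\mu=0$.) After twisting $X$ by an element of $L_x(k)$, we may assume that $\check\mu\in X_*(T)$. Then $\xi$ vanishes on the vectors of $\check\mu$-weight $\ge0$.

Let $y=x+\varepsilon\check\mu$ with $\varepsilon>0$ small. The Lie algebra of $K_{y,r}$ is spanned by $\Lie K$ and the vectors of $x$-degree $r$ and $\check\mu$-weight $\ge0$. So $X$ is $K_{y,r}$-equivariant. Since $K_{y,r}=K_{y,r'+}$ for some $0\le r'<r$, this contradicts the minimality of $r$.

\subsection{The case $r=0$}
Write $L=L_x$ and $\mathfrak l=\Lie L$. Let $N_L\subset L$ be a maximal unipotent subgroup, with Lie algebra $\mathfrak n_L$. The quotient $\bar X=X/\beta(\mathfrak n_L)X$ is equivariant for $N_LK$. This group is conjugate to $I_0$, so $\bar X\in\mK$.

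Let $g\in L(\mO(L))$ be the tautological point. Weak equivariance identifies ${}^g(\mO(L)\otimes X)$ with $\mO(L)\otimes X$, and carries $\beta(a)$ to $\beta(\Ad_ga)$. Therefore
\[
X'=(\mO(L)\otimes X)\big/\beta(\Ad_g\mathfrak n_L)(\mO(L)\otimes X)\simeq{}^g(\mO(L)\otimes\bar X)
\]
lies in $\mK$. We claim that the map $X\to X'$ given by the constant functions is injective. This implies $X\in\mK$, which is the required contradiction.

The claim is a form of the submodule theorem of \cite{BB2}, and it may be checked after applying $\omega$. Regard $V=\omega(X)$ as a module over $\mathfrak l\otimes k$ by means of $\beta$. It has central character $\xi$. Let $\mathcal B$ be the flag variety of $L$ over $k$, and let $\mathcal D_\nu$ be the twisted differential operators on it for a dominant weight $\nu$ lying over $\xi$.

By \cite{BB}, global sections are exact on $\mathcal D_\nu$-modules, and $\Gamma(\mathcal B,\mathcal D_\nu)=U(\mathfrak l)\otimes_Zk$. So the map
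\[
V\to\Gamma(\mathcal B,\mathcal D_\nu\otimes_{U(\mathfrak l\otimes k)}V)
\]
is an isomorphism. The tautological bundle of nilpotent radicals $\underline{\mathfrak n}\subset\mO_{\mathcal B}\otimes\mathfrak l$ maps to zero in $\mathcal D_\nu$. Hence $V$ already injects into the global sections of $(\mO_{\mathcal B}\otimes_kV)/\underline{\mathfrak n}(\mO_{\mathcal B}\otimes_kV)$. Pullback along the faithfully flat map $L_k\to\mathcal B$ embeds these sections in $\omega(X')$. This proves the claim and Proposition \ref{dev}. \qed

\section{Proof of Proposition \ref{iwa}}\label{s5}

\subsection{Whittaker objects}
Let $P=t^{-\check\rho}G[[t]]t^{\check\rho}$, with pro-unipotent radical $P^+$, and put $U=t^{-\check\rho}Nt^{\check\rho}$. Let $\psi$ be the Drinfeld--Sokolov character of $U$, extended trivially to $P^+$. It is non-degenerate. We call an object \emph{Whittaker} if it is $(UP^+,\psi)$-equivariant; this is the condition that defines $\mathrm{Whit}^{\le1}$ in \cite{R1}. Since all Iwahori subgroups are conjugate, we may take
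\[
I_0=(t^{-\check\rho}N^-t^{\check\rho})\,P^+ .
\]
Let $\mW\in\mA$ be the irreducible Whittaker $D$-module attached to the orbit of the unit point of $\GR$. We use two known results.

\begin{thm}\label{whit}\leavevmode
\begin{enumerate}
\item The functor $V\mapsto\mW\star V$ is an equivalence from $\Rep\cG$ to the category of Whittaker objects of $\mA$.
\item Put $\Psi'=\Psi[-\langle2\rho,\check\rho\rangle]$. Then $\Psi'$ is an exact, fully faithful, $\ZC$-linear functor from Whittaker $\gc$-modules to discrete $\ZC$-modules. For $M\in\KL$, the complex $\mW\star M$ is concentrated in degree $0$, and $\Psi'(\mW\star M)\simeq\Psi(M)$ naturally in $M$.
\end{enumerate}
\end{thm}

Part (1) is the geometric Casselman--Shalika theorem \cite{FGV}, in the form given in \cite[\S2]{ABBGM}. Part (2) is Raskin's affine Skryabin theorem at the critical level, combined with the properties of the functors $\mathrm{Whit}^{\le0}\to\mathrm{Whit}^{\le1}\hookrightarrow\mathrm{Whit}$; see \cite[Theorems 2.7.1 and 5.1.1, Lemma 5.3.1, and \S7]{R1}.

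\begin{lemma}\label{whitcase}
For Whittaker objects $X\in\mH$ and $M\in\mM$, we have $L_i\Phi(X)=0$ for $i>0$, and $\eta_X$ and $\epsilon_M$ are isomorphisms.
\end{lemma}

\begin{proof}
By Theorem \ref{whit}(1) and descent along $\mP$, the functor $\mN\mapsto\mW\star(\mR\otimes_{\zl}\mN)$ identifies $\zl$-modules with Whittaker objects of $\mH$. By part (2) of that theorem, $\mW\star(\bV^\lambda\otimes_{\zl}\mN)$ is exact in $\mN$. So $\mW\star\bV^\lambda$ is flat, and \eqref{tor} gives the vanishing.

Under this identification, $\Psi'\Phi$ is the identity functor of $\zl$-modules. Since $\Psi'$ embeds the Whittaker objects of $\mM$ fully faithfully in $\zl$-modules, $\Phi$ is an equivalence between the two Whittaker subcategories. By \eqref{R}, the functor $R$ preserves Whittaker objects, so it restricts to the inverse equivalence.
\end{proof}

\subsection{Averaging and wall-crossing}
Let $U'\subset\LG$ be a finite-dimensional unipotent subgroup with a character $\psi'$. We write $\Av^{U',\psi'}$ for the $*$-averaging functor shifted by $[\dim U']$. On a module $M$ it is given by a de Rham complex, whose underlying complex of vector spaces is the homological Chevalley complex
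\begin{equation}\label{av}
C_\bullet\big(\Lie U',\ \mO(U')\otimes M\otimes\bC_{-\psi'}\big).
\end{equation}
The same complex defines averaging for modules over a parahoric subalgebra of $\gc$ containing $\Lie U'$, compatibly with restriction.

Put $\Wh=\Av^{U,\psi}$. For a simple affine reflection $s$, let $U_s\subset I_0$ and $U_{-s}$ be the two corresponding root subgroups, and let $e_s,h_s,f_s\in\gc$ be the corresponding $\mathfrak{sl}_2$-triple. Let $\psi_s$ be the character of $U_{-s}$ with $\psi_s(f_s)=1$, and put
\[
\Theta_s=\Av^{U_s,0}\circ\Av^{U_{-s},\psi_s}.
\]
Each of these subgroups normalizes the pro-unipotent radical of the relevant parahoric. So $\Wh$ sends $I_0$-equivariant complexes to Whittaker complexes, and $\Theta_s$ preserves $I_0$-equivariance.

In the proofs of the next three lemmas we conjugate by $t^{-\check\rho}\dot w_0\in G_{ad}(\!(t)\!)$, which fixes $\ZC$. For statements about modules we may thus assume that $P=G[[t]]$, that $I_0$ is the preimage of $N$, and that $U=N^-$. A \emph{singular vector} is a nonzero $\mathfrak h$-eigenvector killed by $\Lie I_0$. If its weight is $\nu$, we call $\nu+\rho$ its \emph{parameter}.

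\begin{lemma}\label{sing}
Every nonzero $M\in\mM^{I_0}$ has a singular vector with parameter in $W(\lambda+\rho)$.
\end{lemma}

\begin{proof}
On vectors killed by $t\g[[t]]$, the operator $S_{j,0}$ acts by a central element of $U(\g)$ with symbol $p_j$. These elements generate the center of $U(\g)$. Each $S_{j,0}$ acts on $\bV^\lambda$ by a scalar, hence by the same scalar on $M$. So the center of $U(\g)$ acts on the nonzero space of $I_0$-invariant vectors of $M$ as it does on the irreducible module of highest weight $\lambda$. By Harish-Chandra's theorem, $\mathfrak h$ acts locally finitely on this space, with weights in $W(\lambda+\rho)-\rho$.
\end{proof}

\begin{lemma}\label{avexact}
The functors $\Wh$ and $\Theta_s$ send $I_0$-equivariant objects of $\mM$, $\mA$ and $\mH$ to complexes concentrated in degree $0$. Hence they are exact on these objects.
\end{lemma}

\begin{proof}
The functor $-\star\bV^0$ is exact, faithful and commutes with averaging. So it suffices to treat $\mM$, for every $\lambda$.

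An $\mathfrak{sl}_2$-module on which both $e$ and $f-1$ are locally nilpotent is zero. Indeed, the operator $\exp(e)\exp(1-f)\exp(e)$ conjugates $e$ to $-f$, so $f$ is locally nilpotent as well. Each of the two averaging functors in $\Theta_s$ lives in degrees $-1$ and $0$, and its cohomology in degree $-1$ is a module of this kind. So $\Theta_s$ is exact. This argument applies equally to modules over the minimal parahoric subalgebra attached to $s$ on which $e_s$ is locally nilpotent.

By Lemma \ref{sing}, any $M\in\mM^{I_0}$ has a well-ordered exhaustive filtration whose subquotients are highest weight modules. As a $\g$-module, each subquotient is a union of objects of the category $\mO$. By Kostant's theorem, $H_i(\Lie N^-,V\otimes\bC_{-\psi})=0$ for $i>0$ and $V$ in the category $\mO$; see \cite[\S4]{K} and \cite[\S2]{A}. The module $\mO(N^-)$ is a union of iterated extensions of trivial modules. So \eqref{av} shows that $\Wh(M)$ is concentrated in degree $0$.
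\end{proof}

\begin{lemma}\label{detect}
Let $X$ be a nonzero $I_0$-equivariant object of $\mM$, $\mA$ or $\mH$. Then there are simple affine reflections $s_1,\dots,s_l$ with $\Wh\,\Theta_{s_l}\cdots\Theta_{s_1}(X)\ne0$.
\end{lemma}

\begin{proof}
As before, we may assume that $X=M\in\mM^{I_0}$. We denote the finite part of an affine root, or of an element of the affine Weyl group, by a bar. Let $v\in M$ be a singular vector with parameter $\zeta\in W(\lambda+\rho)$. At the critical level, $h_s$ acts on $v$ by $\langle\zeta,\bar\alpha_s^\vee\rangle-1$ for every simple affine root $\alpha_s$, including $\alpha_0$.

\emph{Step 1. If $\zeta$ is antidominant, then $\Wh(M)\ne0$.} The $\g$-submodule generated by $v$ is an irreducible Verma module, so it is free over $U(\Lie N^-)$. By \eqref{av} its image under $\Wh$ is nonzero. The vanishing in the proof of Lemma \ref{avexact} also applies to the quotient of $M$ by this $\g$-submodule. So that image embeds in $\Wh(M)$.

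\emph{Step 2. If $\langle\zeta,\bar\alpha_s^\vee\rangle=-n<0$, then $\Theta_sM$ has a singular vector with parameter $\bar s\zeta$.} Let $V\subset M$ be generated by $v$ under the minimal parahoric subalgebra attached to $s$. Then $\Theta_sV\subset\Theta_sM$. On both $V$ and $\Theta_sV$ the pro-nilpotent radical acts by zero, and the center of the Levi subalgebra acts by one and the same character.

As an $\mathfrak{sl}_2$-module, $V$ is the irreducible Verma module of highest weight $-n-1$. Localization on $\mathbb P^1$ with the twist $\mO(n-1)$ identifies $V$ with the delta module at the point $0$ fixed by $U_s$. The first averaging turns this into the direct image of the exponential module on $\mathbb P^1\setminus\{\infty\}$. After the second, the fiber over the open $U_s$-orbit is the de Rham cohomology of the exponential module on $\mathbb G_m$, which is one-dimensional.

So the $n$-dimensional irreducible module is a composition factor of $\Theta_sV$, and the only other possible composition factor is $V$. Hence $n-1$ is the highest eigenvalue of $h_s$ on $\Theta_sV$. An eigenvector for it is singular, with parameter $\zeta+n\bar\alpha_s=\bar s\zeta$.

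\emph{Step 3.} Let $w\in W$ be such that $w\zeta$ is antidominant. Since $\zeta$ is regular, we can choose a regular element $\check\mu$ of the coroot lattice such that $\langle\alpha,\check\mu\rangle>0$ exactly when $\langle\zeta,\alpha^\vee\rangle<0$. Let $y$ be the element of the affine Weyl group that acts on real roots by
\[
y(\alpha+m\delta)=w\alpha+(m-\langle\alpha,\check\mu\rangle)\delta .
\]
If $y$ makes the positive root $\alpha+m\delta$ negative, then $\langle\alpha,\check\mu\rangle\ge m\ge0$, and so $\langle\zeta,\alpha^\vee\rangle<0$.

Take a reduced expression $y=s_l\cdots s_1$. The roots $\gamma_i=s_1\cdots s_{i-1}\alpha_{s_i}$ are positive, and $y$ makes them negative. Therefore
\[
\langle\bar s_{i-1}\cdots\bar s_1\zeta,\bar\alpha_{s_i}^\vee\rangle=\langle\zeta,\bar\gamma_i^\vee\rangle<0\qquad(1\le i\le l).
\]
Applying Step 2 repeatedly, we find a singular vector with parameter $w\zeta$ in $\Theta_{s_l}\cdots\Theta_{s_1}M$. Step 1 finishes the proof.
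\end{proof}

\subsection{End of the proof}
Let $F$ range over the functors $\Wh\,\Theta_{s_l}\cdots\Theta_{s_1}$. By Lemmas \ref{avexact} and \ref{detect}, these are exact functors from $I_0$-equivariant objects to Whittaker objects, and together they detect zero objects. They therefore also detect isomorphisms.

Each $F$ commutes with convolution on the right. So it commutes with the bar complex, and by exactness with $L_i\Phi$. The adjunction $(-\star\bV^\lambda,\mathbf R)$ is equivariant, so $F$ commutes with $\mathbf R$. For $M\in\mM^{I_0}$, the complex $\mathbf R(M)$ is bounded below and has $I_0$-equivariant cohomology. By \eqref{R} and Lemma \ref{avexact}, the map $FRM\to RFM$ obtained by adjunction from $F\Phi\simeq\Phi F$ is thus an isomorphism.

For $X\in\mH^{I_0}$ and $M\in\mM^{I_0}$ we obtain identifications
\[
F(L_i\Phi X)=L_i\Phi(FX),\qquad F(\eta_X)=\eta_{FX},\qquad F(\epsilon_M)=\epsilon_{FM}.
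\]
By Lemma \ref{whitcase}, the first object is zero for $i>0$ and the two maps are isomorphisms. This holds for every $F$, and Proposition \ref{iwa} follows. \qed

\end{document}
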